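\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\res}{\upharpoonright}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[The Largest Well Quasi Ordered Class]{The Largest Well Quasi Ordered Class of Linear Orders}
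\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will show that under Martin's Maximum, or under $\PFA^+$, there is a largest class of linear orders which is closed under suborders and well quasi ordered by embeddability. It is generated by sums and countable unions from the well orders, their reverses, the sets of at most $\aleph_1$ reals and the Aronszajn lines. This class is better quasi ordered, and the suborders of any linear order outside it contain a copy of $(\Pow(\omega_1),\subseteq)$. For orders of size $\aleph_1$, $\PFA$ is enough. This determines exactly how far Laver's theorem extends under these axioms.
\end{abstract}

\maketitle

\section{Introduction}

A class of linear orders is \emph{well quasi ordered}, or \emph{wqo}, if it has no infinite descending sequence and no infinite antichain with respect to embeddability. Fra\"\i ss\'e's conjecture \cite{Fraisse}, that the countable orders form such a class, was settled by the following theorem.

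\begin{thm}\cite{Laver}\label{laver}
The $\sigma$-scattered linear orders are well quasi ordered.
\end{thm}

Here an order is $\sigma$-scattered if it can be covered by countably many suborders, none of which embeds the rationals. Laver closed his paper by asking what happens beyond this class. Call a class of linear orders \emph{hereditary} if it is closed under suborders. One precise form of the problem is the following.

\begin{question}\label{q}
Which hereditary classes of linear orders are well quasi ordered?
\end{question}

Lamei Ramandi and Moore \cite{LRM} obtained, from a supercompact cardinal, a model of $\CH$ in which every such class consists of $\sigma$-scattered orders. So Theorem \ref{laver} cannot be improved in $\ZFC$. In other models one can enlarge Laver's class by a \emph{minimal} non-$\sigma$-scattered order, that is, one which embeds into each of its non-$\sigma$-scattered suborders. The classical examples are real and Aronszajn types \cite{BA,AS}. Lamei Ramandi \cite{LR} forced an example containing neither of these, and examples of larger cardinality were found by Cummings, Eisworth and Moore \cite{CEM} and by Shalev \cite{Shalev}.

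The strongest positive results come from the proper forcing axiom $\PFA$. Under $\PFA$ any two sets of $\aleph_1$ reals are biembeddable \cite{BA,BPFA}. Using Moore's theorems on Aronszajn lines \cite{basis,universal}, Martinez-Ranero proved the following; labelled versions are due to Dasilva Barbosa \cite{Barbosa}.

\begin{thm}\cite{MR}\label{ranero}
$\PFA$ implies that the Aronszajn lines are well quasi ordered.
\end{thm}

There are two classical obstructions. The suborders of a set of continuum many reals are not wqo, by the method of Dushnik and Miller \cite{DM}. Neither are the suborders of a \emph{Baumgartner type}, which is a lexicographically ordered ladder system on a stationary subset of $\omega_1$, or the reverse of one \cite{newclass}. Ishiu and Moore \cite{IM} showed that under $\PFA^+$ the minimal non-$\sigma$-scattered orders are real or Countryman types, and their analysis led to the next theorem.

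\begin{thm}\cite{LRM}
$\PFA^+$ implies that every non-$\sigma$-scattered linear order contains a real type, a Countryman line or a Baumgartner type.
\end{thm}

These results describe the orders lying immediately above Laver's class. They leave Question \ref{q} open for orders which merely contain real or Aronszajn types. We will answer the question for all linear orders, assuming either $\PFA^+$ or Martin's Maximum $\MM$. Both axioms imply $\PFA$ and are consistent relative to a supercompact cardinal.

Let $\W$ be the smallest class which contains the well orders, the reverse well orders, the sets of at most $\aleph_1$ reals and the Aronszajn lines, and which is closed under isomorphism, suborders, and the following two operations.
\begin{itemize}
\item If $K$ and all $L_k$ $(k\in K)$ are in $\W$, then so is the lexicographic sum $\sum_{k\in K}L_k$.
\item If a linear order is the union of countably many suborders from $\W$, then it is in $\W$.
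\end{itemize}

\begin{thm}\label{mainbqo}
$\PFA$ implies that $\W$ is well quasi ordered. In fact, for every better quasi order $Q$, the $Q$-labelled members of $\W$ are better quasi ordered.
\end{thm}

This contains Theorem \ref{ranero} and extends Theorem \ref{laver}. Our main result is that no further extension is possible. It refers to \emph{layered} orders, introduced in Definition \ref{layered}. Roughly, these are the orders of size $\aleph_1$ which contain stationarily many subsets, each of which is detected at its own countable ordinal and at no other.

\begin{thm}\label{main}
Assume $\MM$ or $\PFA^+$. The following are equivalent for every linear order $L$.
\begin{enumerate}
\item $L\in\W$.
\item There is no infinite descending sequence of suborders of $L$.
\item There is no infinite antichain of suborders of $L$.
\item There is no family $\langle L_A:A\subseteq\omega_1\rangle$ of suborders of $L$ such that $L_A$ embeds into $L_B$ if and only if $A\subseteq B$.
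\item $L$ contains no copy of a set of $\aleph_2$ reals and no layered order.
\end{enumerate}
Consequently a hereditary class of linear orders is well quasi ordered if and only if it is included in $\W$. For orders of size at most $\aleph_1$ the same conclusions follow from $\PFA$.
\end{thm}

It would not be enough to forbid Baumgartner types in (5). There are two kinds of layered orders, and each kind has examples containing neither $\omega_1$ nor $\omega_1^*$; see Examples \ref{ex1} and \ref{ex2}.

Several ideas in the proofs come from earlier work. Our invariants modify the notion of capturing of Ishiu and Moore \cite{IM}. The use of clubs which measure open sets, in order to thin out uncaptured points, is from \cite{LRM}. The condensation arguments in the proof of Theorem \ref{mainbqo} follow the plan of Laver's proof.

Section \ref{back} collects the results we quote and introduces a class $\D$, which will turn out to equal $\W$. In Section \ref{embeddings} we prove that $\D$ is better quasi ordered. Section \ref{obstructions} introduces layered orders. Section \ref{small} shows that every order of size $\aleph_1$ is layered or is in $\D$, and Section \ref{large} deals with larger orders. The proofs of Theorems \ref{mainbqo} and \ref{main} are completed in Section \ref{last}.

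\section{Preliminaries}\label{back}

We write $L\le K$ if $L$ embeds into $K$. The reverse of $L$ is $L^*$, and $2\cdot L$ is obtained by replacing each point of $L$ with two adjacent points. An order is \emph{real} if it embeds into $\R$; a \emph{real type} is an uncountable real order. Doubling countably many points of a real order gives a real order. An \emph{Aronszajn line} is an uncountable order containing no real type and no copy of $\omega_1$ or $\omega_1^*$. A \emph{Countryman line} is an uncountable order whose square is a countable union of chains. Such lines exist and are Aronszajn. We fix a Countryman line $C$ and a set $R$ of $\aleph_1$ reals. Note that $2\cdot C$ is Countryman.

If $P$ is a partition of $L$ into convex sets, $P(x)$ is the piece containing $x$. For $I\subseteq L$, $I/P$ is the ordered set of pieces meeting $I$. Choosing representatives shows that $L/P\le L$.

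A \emph{cut} of $L$ is an initial segment of $L$. A cut $z$ \emph{separates} $a<b$ if $a\in z$ and $b\notin z$, and it \emph{splits} a set if it separates two of its points. A set $Z$ of cuts separates a pair, or splits a set, if one of its members does. The convex set of points which $Z$ does not separate from $x$ is denoted by $[x]_Z$, and $L/Z$ is the ordered set of these classes. If $Z=\{z_n:n\in\omega\}$ then $L/Z$ is real, as witnessed by $x\mapsto\sum\{2^{-n}:x\notin z_n\}$.

\begin{defn}
A \emph{resolution} of a nonempty order $L$ is a family of nonempty convex sets, any two of which are nested or disjoint, which contains $L$ and all singletons, and in which each point lies in only finitely many members. The \emph{children} of a non-singleton member $I$ are the maximal members properly included in $I$. They form a convex partition of $I$, and hence a linear order.

An order is \emph{basic} if it is a well order, a reverse well order, a real order of size at most $\aleph_1$, or embeds into $C$ or $C^*$. The class $\D$ consists of the empty order and the orders having a resolution in which all orders of children are basic.
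\end{defn}

\begin{lem}\label{closure}
\begin{enumerate}
\item $\D$ is hereditary and $\D\subseteq\W$.
\item If $L$ has a resolution in which all orders of children are in $\D$, then $L\in\D$. In particular $\D$ is closed under sums.
\item Let $\langle P_i:i<\lambda\rangle$ be convex partitions of $L$, each refining the earlier ones. Suppose that $\{P_i(x):i<\lambda\}$ is finite for every $x$, and let $P(x)$ be its smallest member. Suppose also that $I/P_i\in\D$ whenever $I$ is $L$ or a piece of some $P_j$, and $i$ is least such that $P_i$ has a piece properly included in $I$. Then $L/P\in\D$.
\end{enumerate}
\end{lem}

\begin{proof}
The nonempty traces of a resolution on a suborder form a resolution, and each new order of children embeds into an old one. Given a resolution witnessing $L\in\D$, the points lying in at most $n$ members form a finitely iterated sum of basic orders. Hence $L\in\W$.

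For (2), choose a witnessing resolution of each order of children, and add the unions of its members to the given resolution. Each point still lies in finitely many members. In (3), $L$ and the pieces of all the $P_i$ induce a resolution of $L/P$ to which (2) applies.
\end{proof}

We will use the following consequences of $\PFA$.

\begin{fact}\label{pfa}
Assume $\PFA$.
\begin{enumerate}
\item $\MA_{\aleph_1}$ holds and $2^{\aleph_0}=\aleph_2$; see \cite{MRP}.
\item\label{reals} \cite{BA,BPFA} Every real order of size at most $\aleph_1$ embeds into every real type.
\item\label{countryman} \cite[Theorem 2.1.12]{walks}, \cite{universal} Every Countryman line embeds into each of its uncountable suborders; see also \cite{MT}.
\item\label{univ} \cite{universal} Every Aronszajn line embeds into $\eta_C$, the lexicographically ordered set of eventually zero sequences in $(C^*+\{0\}+C)^\omega$.
\item\label{branches} \cite{BPFA} A tree of height $\omega_1$ and size $\aleph_1$ has at most $\aleph_1$ cofinal branches.
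\item\label{guess} \cite{VW} For every regular $\lambda\ge\omega_2$ and $p\in H_\lambda$ there is $G\prec H_\lambda$ of size $\aleph_1$ with $p\in G$ which is a \emph{guessing model}: if $d\subseteq B\in G$ and $d\cap D\in G$ for all countable $D\in G$, then $d\cap G=e\cap G$ for some $e\in G$.
\end{enumerate}
\end{fact}

\begin{cor}\label{aline}
$\PFA$ implies that every Aronszajn line is in $\D$.
\end{cor}

\begin{proof}
For each finite sequence $s$ which is empty or has a nonzero last entry, take the set of elements of $\eta_C$ extending $s$. Together with the singletons, these sets form a resolution of $\eta_C$. Each order of children is an $\omega$-sum of copies of $C^*$, followed by a point, followed by an $\omega^*$-sum of copies of $C$. Now use Lemma \ref{closure} and Fact \ref{pfa}(\ref{univ}).
\end{proof}

Next we recall Moore's Mapping Reflection Principle. Let $X$ be uncountable and let $\chi$ be regular with $[X]^\omega\in H_\chi$. An \emph{open stationary mapping} is a function $\Sigma$, defined on a club of countable $M\prec H_\chi$ containing $X$, such that $\Sigma(M)\subseteq[X]^\omega$ and:
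\begin{itemize}
\item each $N\in\Sigma(M)$ has a finite subset $a$ such that every $N'\in[X]^\omega$ with $a\subseteq N'\subseteq N$ is in $\Sigma(M)$;
\item $\Sigma(M)\cap E\cap M\ne\emptyset$ for every club $E\subseteq[X]^\omega$ in $M$.
\end{itemize}
A \emph{reflecting sequence} for $\Sigma$ is a continuous $\in$-chain $\langle M_\nu:\nu<\omega_1\rangle$ in $\dom(\Sigma)$ such that, for each limit $\nu$, we have $M_\mu\cap X\in\Sigma(M_\nu)$ for all sufficiently large $\mu<\nu$. Limit ordinals are nonzero throughout the paper.

\begin{fact}\cite{MRP}\label{mrp}
For each open stationary mapping there is a proper forcing which adds a reflecting sequence whose union is the $H_\chi$ of the ground model. Under $\PFA$ every open stationary mapping has a reflecting sequence.
\end{fact}

The axiom $\MM$ is the forcing axiom for $\aleph_1$ dense sets and posets preserving stationary subsets of $\omega_1$. The axiom $\PFA^+$ strengthens $\PFA$ by requiring that the filter also interpret one given name for a stationary subset of $\omega_1$ as a stationary set.

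Finally we review better quasi orders. An \emph{array} in a quasi order $Q$ is a locally constant map $f:[A]^\omega\to Q$, where $A\subseteq\omega$ is infinite. It is \emph{bad} if $f(X)\not\le f(X^-)$ for all $X$, where $X^-=X\setminus\{\min X\}$. We say $Q$ is \emph{better quasi ordered}, or \emph{bqo}, if it has no bad array. A \emph{$Q$-labelled order} is a linear order with a map into $Q$, which we always denote by $\ell$. Embeddings $h$ of labelled orders must satisfy $\ell(x)\le\ell(h(x))$. Subsets of $Q$ are quasi ordered by \emph{domination}: $U\le V$ if each member of $U$ is below a member of $V$.

\begin{fact}[Nash-Williams; see \cite{NW,Simpson}]\label{bqo}
\leavevmode
\begin{enumerate}
\item\label{ramsey} A locally constant map from $[A]^\omega$ to a finite set is constant on $[B]^\omega$ for some infinite $B\subseteq A$.
\item Every bqo is wqo, and every well order is bqo. Finite unions, finite products and power sets of bqos are bqo.
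\item\label{minimal} Suppose $Q$ is not bqo, and $\lhd$ is a well founded strict partial order on $Q$ such that $p\lhd q$ implies $p\le q$. Then there is a bad array $f:[A]^\omega\to Q$ for which there is no bad $g:[B]^\omega\to Q$ with $B\subseteq A$ and $g(X)\lhd f(X)$ for all $X\in[B]^\omega$.
\item\label{witness} If $f$ is a bad array on $[A]^\omega$ of $Q$-labelled well orders, there is a bad $g:[B]^\omega\to Q$ with $B\subseteq A$ such that $g(X)$ is always a label of $f(X)$. Likewise, for a bad array $f$ of subsets of $Q$ there is a bad array $g$ with $g(X)\in f(X)$.
\end{enumerate}
\end{fact}

The downward closed subsets of a wqo are well founded under inclusion. Also, by the relation $\omega_1\to(\omega_1,\omega)^2$, every $\omega_1$-sequence in a wqo has a nondecreasing subsequence of length $\omega_1$.

\medskip
\emph{We assume $\PFA$ throughout Sections \ref{embeddings}--\ref{large}.}

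\section{Embeddings of labelled orders}\label{embeddings}

In this section we show that $\D$ is bqo. We first need a version of Baumgartner's theorem in which each point has its own target set. Its proof uses the club method of \cite{BA,ARS}.

\begin{lem}\label{targets}
Let $K\subseteq\R$ have size at most $\aleph_1$. For each $x\in K$ let $Y_x\subseteq\R$ have uncountable intersection with every nonempty open interval. Then there is a strictly increasing $h:K\to\R$ with $h(x)\in Y_x$ for all $x$.
\end{lem}

\begin{proof}
Since $\CH$ can be forced by a $\sigma$-closed poset, it suffices to show that under $\CH$ some ccc poset adds such a function. We can then apply $\PFA$ to the two step iteration.

So assume $\CH$. Take a continuous $\in$-chain $\langle M_\alpha:\alpha<\omega_1\rangle$ of countable elementary submodels of a large $H_\theta$, with $\langle Y_x:x\in K\rangle\in M_0$. Its union contains all reals and all closed subsets of each $\R^n$. The \emph{rank} of a real is the least $\alpha$ such that it belongs to $M_{\alpha+1}$. Choose an injection $\sigma:K\to\omega_1$ with $\sigma(x)$ greater than the rank of $x$. By elementarity there is a countable $D_x\subseteq Y_x$, dense in $\R$, consisting of reals of rank $\sigma(x)$. Our poset consists of the finite strictly increasing partial functions $p$ on $K$ with $p(x)\in D_x$. Any point of $K$ can be added to the domain of a condition, so only the chain condition needs proof.

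Let uncountably many conditions be given. We may assume that their domains form a $\Delta$-system and that they agree on the root. We may also assume that there are rational intervals $I_1<\dots<I_m$ and $J_1<\dots<J_m$ such that each condition consists of one pair from each $I_i\times J_i$. List the pairs outside the root in increasing order, as a tuple $(x_1,y_1,\dots,x_n,y_n)$. Two of the conditions are compatible provided that their tuples satisfy
\begin{equation}\label{sign}
(x_i-x_i')(y_i-y_i')>0\qquad\text{for all }i\le n.
\end{equation}
This is an open requirement, so it suffices to satisfy it with two members of the closure $F$ of the set of tuples.

Fix $\gamma$ with $F\in M_\gamma$, and one of our tuples whose coordinates all have rank above $\gamma$. Let $\alpha_1<\dots<\alpha_k$ be the ranks which occur, and regroup the coordinates into blocks $v_1,\dots,v_k$ according to rank. Each block has at most one $y$-coordinate, and $y_i$ is in a later block than $x_i$.

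Call a set of tuples \emph{big} if for each countable set of reals it has a member with no coordinate in that set. The sets which are not big form a $\sigma$-ideal. If $G$ is big and $y$ is one of its coordinates, there is a rational $r$ such that both $G\cap\{y<r\}$ and $G\cap\{y>r\}$ are big. Otherwise let $t\in[-\infty,\infty]$ be the supremum of those $r$ for which $G\cap\{y<r\}$ is not big. Then none of $G\cap\{y<t\}$, $G\cap\{y=t\}$, $G\cap\{y>t\}$ is big, which is absurd.

We define sets $F_j\in M_\gamma$ with $(v_1,\dots,v_j)\in F_j$ by downward recursion, starting with $F_k=F$. The fiber of $F_j$ over $(v_1,\dots,v_{j-1})$ belongs to $M_{\alpha_j}$ and contains $v_j$, which has no coordinate in $M_{\alpha_j}$. So this fiber is big. If block $j$ has a $y$-coordinate, fix a rational $r_j$ dividing the fiber into two big parts along that coordinate. Let $F_{j-1}$ consist of all tuples whose fiber in $F_j$ is big and, when $r_j$ is defined, is divided by $r_j$ into two big parts.

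Now start from the empty tuple in $F_0$ and choose two members of $F$ block by block. Bigness lets us make corresponding coordinates different. When we reach $y_i$, the coordinates $x_i\ne x_i'$ have been chosen, and we put $y_i,y_i'$ on the appropriate sides of $r_j$. This gives (\ref{sign}).
\end{proof}

A \emph{shape} is an infinite regular cardinal, the reverse of one, or one of $C$, $C^*$, $R$. Under embeddability the shapes are a finite union of well ordered chains, so they are bqo. A labelled order $Y$ is \emph{uniform} if it is real, has size $\aleph_1$, has no endpoints, and for all $y\in Y$ and $c<d$ in $Y$ there are uncountably many $y'\in Y\cap(c,d)$ with $\ell(y')\ge\ell(y)$. Such a $Y$ is isomorphic to a dense subset of $\R$.

\begin{defn}
The \emph{profile} $\pi(L)$ of a labelled order $L$ is the triple
\[
\bigl(\{B: B\text{ is a shape and }2\cdot B\le L\},\ \ \ell[L],\ \ \{\ell[Y]:Y\subseteq L\text{ is uniform}\}\bigr).
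\]
Labels are ignored in the first coordinate. Profiles are compared by domination in each coordinate.
\end{defn}

If $L'\subseteq L$ then $\pi(L')\le\pi(L)$. In the rest of this section an \emph{interval} of a dense order $K$ is a set $(a,b)$ with $a<b$ in $K$.

\begin{lem}\label{embed}
Let $L\in\D$ and $K$ be labelled by the same quasi order. Suppose that $\ell[L]$ is wqo, that $K$ is dense with at least two points, and that $\pi(L)\le\pi(I)$ for every interval $I$ of $K$. Then $L$ embeds into $K$ as a labelled order.
\end{lem}

\begin{proof}
Say that an order $B$ \emph{fits} if every interval of $K$ includes a family of disjoint intervals ordered like $B$. By density all countable orders fit. A shape $B$ with $2\cdot B\le L$ fits by hypothesis. Since $2\cdot\kappa\cong\kappa$ for infinite cardinals $\kappa$, induction shows that every ordinal $\beta\le L$ fits: a limit $\beta$ is a $\cf(\beta)$-sum of smaller ordinals. The same holds for reverse ordinals. If an uncountable $B\subseteq C$ embeds into $L$, then $2\cdot C\le L$ by Fact \ref{pfa}(\ref{countryman}), so $B$ fits; similarly for $C^*$. If $2\cdot R\le L$ then all real orders of size at most $\aleph_1$ fit, by Fact \ref{pfa}(\ref{reals}).

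Call a subset of $L$ \emph{small} if it embeds, with its labels, into every interval of $K$. Singletons are small, and so is a sum of small sets indexed by a countable order.

We claim that every real $Y\subseteq L$ of size at most $\aleph_1$ is small. For $x,y\in Y$ let $x\approx y$ if the closed interval of $Y$ between them is small. This is an equivalence relation with convex classes. Each class has countable cofinality and coinitiality, and hence is small. Suppose there is more than one class. Between any two classes there are then uncountably many others, and only countably many classes have more than one point. Let $Y'$ be the union of the one point classes. For $a<b$ in $Y'$ put
\[
U(a,b)=\{q\in\ell[L]:\ell(y)\ge q\text{ for uncountably many }y\in Y'\cap(a,b)\}.
\]
Choose $a<b$ such that $U=U(a,b)$ is minimal under inclusion, and let $Y''=\{y\in Y'\cap(a,b):\ell(y)\in U\}$. Only countably many points of $Y'\cap(a,b)$ are outside $Y''$. Otherwise some $\omega_1$-sequence of distinct such points has nondecreasing labels, and its first label is in $U$. It follows from this and the minimality of $U$ that $Y''$ is uniform.

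Let $I$ be an interval of $K$. There is a uniform $V\subseteq I$ with $\ell[Y'']\le\ell[V]$. Take the ordered set of classes strictly between $a$ and $b$, and double the countably many classes which are not points of $Y''$. The result is a real order of size $\aleph_1$. By Lemma \ref{targets} it embeds into $V$ in such a way that each $y\in Y''$ goes to a point with label at least $\ell(y)$. Each doubled class is small, so it embeds into the interval of $K$ between its two images. Thus $Y\cap(a,b)$ is small. Hence $a\approx b$, and this contradiction proves the claim.

Now fix a resolution witnessing $L\in\D$. By recursion down the resolution we assign an interval of $K$ to each non-singleton member, and a point with label at least $\ell(x)$ to each $\{x\}$. The objects assigned to the children of $J$ are to be disjoint, in the correct order, and inside the interval assigned to $J$. If the order of children of $J$ fits, this is immediate. If it does not fit, then it is real and $2\cdot R\not\le L$. By Fact \ref{pfa}(\ref{reals}) only countably many children have more than one point. Take two points from each of these, together with all the one point children. By the claim this set embeds into the interval assigned to $J$, which provides the required points and intervals. Every singleton is reached after finitely many steps, so we obtain an embedding of $L$.
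\end{proof}

\begin{thm}\label{Dbqo}
If $Q$ is bqo, then the $Q$-labelled members of $\D$ are bqo.
\end{thm}

\begin{proof}
We may fix an infinite bound on the size of all orders considered and identify isomorphic labelled orders, so that the classes below are sets. Call a labelled order $K$ \emph{homogeneous} if $K\in\D$, $K$ is dense with at least two points, $\ell[K]$ is wqo, and $\pi(K)\le\pi(I)$ for every interval $I$ of $K$.

Let $\F$ be the smallest class of $Q$-labelled orders which contains the singletons and contains $\sum_{k\in K}L_k$ whenever all $L_k$ are in $\F$, $K\neq\emptyset$, and one of the following holds:
\begin{enumerate}
\item[(a)] $K$ is a well order;
\item[(b)] $K$ is a reverse well order;
\item[(c)] $K$, labelled by $k\mapsto L_k$, is homogeneous.
\end{enumerate}
The \emph{rank} of a member of $\F$ is the stage at which it is generated. For each non-singleton member fix a representation of one of these forms with summands of smaller rank. Let $L\lhd L'$ if $L\le L'$ and $L$ has smaller rank than $L'$.

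We first show that $\F$ is bqo. If not, let $f$ be a bad array as in Fact \ref{bqo}(\ref{minimal}). By Fact \ref{bqo}(\ref{ramsey}), and since $Q$ is bqo, we may assume that no $f(X)$ is a singleton and that all representations are of the same form. Let $K_X$ be the index order of $f(X)$, labelled by the summands. Then $X\mapsto K_X$ is a bad array of $\F$-labelled orders. It suffices to find a bad array $g$, on a possibly smaller domain, such that $g(X)$ is always a label of $K_X$, since then $g(X)\lhd f(X)$.

In cases (a) and (b) this is Fact \ref{bqo}(\ref{witness}). In case (c), Lemma \ref{embed} gives $\pi(K_X)\not\le\pi(K_{X^-})$ for all $X$. We may assume that the failure always occurs in the same coordinate. This is not the first coordinate, as the shapes are bqo. One application of Fact \ref{bqo}(\ref{witness}) for the second coordinate, or two for the third, produces $g$. So $\F$ is bqo.

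Now we show that every nonempty $Q$-labelled $L\in\D$ is in $\F$. Let $x\approx y$ if every nonempty convex subset of the closed interval between $x$ and $y$ is in $\F$. This is an equivalence relation with convex classes. A nonempty convex subset of a class is a reverse well ordered sum of bounded convex subsets followed by a well ordered sum of such subsets, so it is in $\F$. It remains to see that there is only one class.

Otherwise the quotient $K$ is dense, since adjacent classes would merge. Also $K\in\D$. Label each point of $K$ by the corresponding class, which is a member of the bqo $\F$. The profiles of intervals of $K$ are wqo, so some interval $I$ has minimal profile. Every convex subset of $I$ with at least two points is then homogeneous. Take $x<y$ in different classes belonging to $I$. A convex subset of $[x,y]$ consists of a convex union of whole classes and at most two convex parts of classes. So, if nonempty, it is in $\F$. Hence $x\approx y$, a contradiction.
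\end{proof}

\section{Layered orders}\label{obstructions}

We turn to the obstructions. Call $L$ \emph{wild} if there are suborders $L_A$ $(A\subseteq\omega_1)$ such that $L_A\le L_B$ if and only if $A\subseteq B$. The suborders of a wild order contain infinite descending sequences and infinite antichains. The first lemma is the classical argument of \cite{DM}.

\begin{lem}\label{dm}
Every set $L$ of $2^{\aleph_0}$ reals is wild.
\end{lem}

\begin{proof}
Let $f_\eta$ $(\eta<2^{\aleph_0})$ list the injective Borel functions from Borel subsets of $\R$ to $\R$. A strictly increasing partial function on $\R$ extends to a nondecreasing map $\R\to[-\infty,\infty]$, which has only countably many nontrivial fibers. So it agrees with some $f_\eta$ at all but countably many points of its domain.

Choose distinct $y_\xi\in L$ $(\xi<2^{\aleph_0})$ so that $y_\xi$ differs from $f_\eta(y_\zeta)$ and $f_\eta^{-1}(y_\zeta)$ for all $\eta,\zeta<\xi$. If $f_\eta(y_\xi)=y_\zeta$ and $\xi\ne\zeta$, then $\xi\le\eta$. Hence an embedding between subsets of $\{y_\xi:\xi<2^{\aleph_0}\}$ moves fewer than $2^{\aleph_0}$ points. Partition this set into pieces of size $2^{\aleph_0}$ indexed by $\omega_1$, and let $L_A$ be the union of the pieces with index in $A$.
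\end{proof}

A \emph{model for} $L$ is a countable $M\prec H_\theta$ with $L\in M$, where $\theta\ge\omega_2$ is regular and $\Pow(\Pow(L))\in H_\theta$.

\begin{defn}
Let $x\in L$ and let $M$ be any set. A set $Z$ of cuts of $L$ \emph{traps $x$ over $M$} if it separates every pair $a,b\in M\cap L$ with $a<x<b$. We say $M$ \emph{traps} $x$ if some countable $Z\in M$ traps $x$ over $M$. Otherwise $x$ is \emph{free} over $M$. We say $M$ \emph{weakly traps} $x$ if some $Z\in M$ of size at most $\aleph_1$ traps $x$ over $M$.
\end{defn}

Trapping by a single cut is essentially capturing in the sense of \cite{IM}. Allowing countably many cuts makes real types invisible. Two points have the \emph{same position} over $M$ if they compare in the same way with every element of $M\cap L$. Whether $M$ traps $x$ depends only on the position of $x$. We write $[x]_M$ for $[x]_Z$, where $Z$ is the set of all cuts in $M$.

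\begin{lem}\label{trap}
Let $M$ be a model for $L$ and $x\in L$.
\begin{enumerate}
\item If $x\in M$ then $M$ traps $x$.
\item\label{meets} Suppose $x$ is free over $M$. Then $[x]_Z$ meets $M$ on both sides of $x$ for every countable set of cuts $Z\in M$. Moreover $[x]_M$ is the set of points with the same position over $M$ as $x$, so all its points are free.
\item\label{sub} Suppose $x\in K\subseteq L$ and $K\in M$. Then $M$ traps $x$ in $K$ if and only if it traps $x$ in $L$, and the same holds for weak trapping. The class $[x]_M$ computed in $K$ is the trace of the class computed in $L$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) use the cut $(-\infty,x)$. The first part of (2) restates the definition. Applied to a single cut, it shows that no cut in $M$ separates $x$ from a point with the same position. The converse holds because the cuts adjacent to points of $M$ are in $M$.

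In (3), the cuts of $K$ in $M$ are exactly the traces of the cuts of $L$ in $M$. This gives the last statement and the implications from $L$ to $K$. Suppose $Z\in M$ traps $x$ over $M$ in $K$. If for all $a<x<b$ with $a,b\in M\cap L$ both $[a,x)$ and $(x,b]$ meet $M\cap K$, then the downward closures of the members of $Z$ trap $x$ in $L$. Otherwise, by symmetry, we may assume that $b\in M\cap L$, $b>x$ and $(x,b]\cap M\cap K=\emptyset$. Let $z\in M$ be the downward closure in $L$ of $K\cap(-\infty,b]$. Then $x\in z$. If some $c\in M\cap z$ were above $x$, elementarity would give a point of $M\cap K$ in $[c,b]$. So $\{z\}$ traps $x$ in $L$.
\end{proof}

For the rest of this section $|L|\le\aleph_1$. A \emph{filtration} for $L$ is a continuous $\in$-chain $\langle M_\alpha:\alpha<\omega_1\rangle$ of models for $L$, all elementary in the same $H_\theta$. Given one, we put $L_\alpha=L\cap M_\alpha$ and let $Z_\alpha$ be the set of cuts in $M_\alpha$. Thus $L=\bigcup_\alpha L_\alpha$ and $Z_\alpha\in M_{\alpha+1}$. The sets $[x]_\alpha=[x]_{M_\alpha}$ are the \emph{$\alpha$-classes}. A point is \emph{free at $\alpha$} if it is free over $M_\alpha$, and
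\[
F_\alpha=\{[x]_\alpha:x\text{ is free at }\alpha\}.
\]
The set of $\alpha$ at which a given point is free is closed. Indeed, if $\delta$ is a limit and $Z\in M_\delta$ traps $x$ over $M_\delta$, then $Z$ witnesses that $M_\alpha$ traps $x$ for all sufficiently large $\alpha<\delta$.

\begin{lem}\label{invariant}
\begin{enumerate}
\item\label{refine} For every countable set $Z$ of cuts there is $\alpha$ such that $Z_\alpha$ separates all pairs separated by $Z$.
\item\label{indep} Let $K\subseteq L$, and take any filtrations for $K$ and for $L$. For club many $\delta$, the members of $F_\delta$ for $K$ are exactly the nonempty traces on $K$ of the members of $F_\delta$ for $L$.
\end{enumerate}
\end{lem}

\begin{proof}
The pairs $(\alpha,L_\alpha\cap(-\infty,x))$ with $x\in L$ form a tree of size at most $\aleph_1$ under restriction. A cut $z$ of uncountable cofinality gives a cofinal branch $\{(\alpha,L_\alpha\cap z):\alpha<\omega_1\}$, from which it can be recovered. By Fact \ref{pfa}(\ref{branches}) there are at most $\aleph_1$ such cuts, so each belongs to some $M_\alpha$. Any other cut has a countable cofinal subset $D$ and can be replaced by the cuts $(-\infty,d]$ for $d\in D$. This proves (1).

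For (2), first let $K=L$. By (1), for club many limit $\delta$ the two $\delta$th models contain the same points of $L$, and for any countable set of cuts in either model there is one in the other which separates at least the same pairs. These models have the same free points, and by Lemma \ref{trap}(\ref{meets}) they give the same $F_\delta$. In the general case we may therefore use a single filtration for both orders, with $K\in M_0$. Now apply Lemma \ref{trap}(\ref{sub}).
\end{proof}

\begin{defn}\label{layered}
A set $Y\subseteq L$ is \emph{$1$-large at $\gamma$} if it meets some member of $F_\gamma$, and \emph{$2$-large at $\gamma$} if it meets uncountably many. For $i\in\{1,2\}$, a \emph{layering of kind $i$} is a sequence $\langle Y_\delta:\delta\in S\rangle$ of subsets of $L$, with $S\subseteq\omega_1$ stationary, such that for club many $\gamma$:
\begin{itemize}
\item if $\gamma\in S$ then $Y_\gamma$ is $i$-large at $\gamma$;
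\item $\bigcup\{Y_\delta:\delta\in S\setminus\{\gamma\}\}$ is not $i$-large at $\gamma$.
\end{itemize}
An order is \emph{layered} if it has size $\aleph_1$ and has a layering of either kind.
\end{defn}

By Lemma \ref{invariant}(\ref{indep}), being a layering does not depend on the filtration, nor on whether we work in $L$ or in a suborder which includes all the $Y_\delta$.

\begin{prop}\label{wild}
Every layered order is wild. If a layered order is the union of countably many suborders, one of them is layered.
\end{prop}

\begin{proof}
Let $\langle Y_\delta:\delta\in S\rangle$ be a layering of $L$ of kind $i$. Partition $S$ into stationary sets $S_\xi$ $(\xi<\omega_1)$ and put
\[
L_A=\bigcup\{Y_\delta:\delta\in S_\xi\text{ for some }\xi\in A\}.
\]
Suppose $f:L_A\to L_B$ is an embedding and $\xi\in A\setminus B$. Use a filtration with $f\in M_0$. By Lemma \ref{trap}(\ref{sub}), applied to the domain and to the range of $f$, points which are free at $\gamma$ are mapped to such points, and points in different $\gamma$-classes remain in different $\gamma$-classes. So $L_B$ is $i$-large at all but nonstationarily many $\gamma\in S_\xi$. This contradicts the second clause of Definition \ref{layered}. Hence $L$ is wild.

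If $L=\bigcup_nK_n$, there is $n$ such that the set $S'$ of $\delta\in S$ for which $Y_\delta\cap K_n$ is $i$-large at $\delta$ is stationary. Then $\langle Y_\delta\cap K_n:\delta\in S'\rangle$ is a layering of $K_n$.
\end{proof}

\begin{lem}\label{criterion}
Suppose $E$ is a club, and for stationarily many $\delta$ there is a point $x_\delta$, free at $\delta$, such that $\{\gamma\in E\cap\delta:x_\delta\text{ is free at }\gamma\}$ is bounded in $\delta$. Then $L$ is layered.
\end{lem}

\begin{proof}
By pressing down, a single bound $\gamma_0$ works for all $\delta$ in a stationary set $S$. For club many $\gamma\in E$ we have $\gamma>\gamma_0$ and $x_\delta\in M_\gamma$ for all $\delta\in S\cap\gamma$. For such $\gamma$, no $x_\delta$ with $\delta\in S\setminus\{\gamma\}$ is free at $\gamma$. So $\langle\{x_\delta\}:\delta\in S\rangle$ is a layering of kind $1$.
\end{proof}

The next two examples are not needed later, but they show that Baumgartner types do not account for all layered orders. Both use the following observation. Suppose $L$ contains neither $\omega_1$ nor $\omega_1^*$, and $x\notin M$. A convex set in $M$ has countable cofinal and coinitial subsets in $M$, so if it contains $x$ then it meets $M$ on both sides of $x$. Thus $x$ is free provided each countable $Z\in M$ fails to split some convex set in $M$ containing $x$. Below, $M$ is a model containing the objects defined and $\gamma=M\cap\omega_1$.

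\begin{example}\label{ex1}
Take distinct reals $r_\xi$ $(\xi<\omega_1)$, and an increasing cofinal map $c_\delta:\omega\to\delta$ for each limit $\delta<\omega_1$. Let $L$ consist of the sequences $x_\delta=\langle r_{c_\delta(n)}:n\in\omega\rangle$, ordered lexicographically. As a suborder of $\R^\omega$ it contains neither $\omega_1$ nor $\omega_1^*$.

A countable $Z\in M$ splits the set of extensions of $s$ for only countably many finite sequences $s$. The indices occurring in these are bounded below $\gamma$, so $x_\gamma$ is free. If $\delta<\gamma$ then $x_\delta\in M$. If $\delta>\gamma$, let $s=x_\delta\res n$ be the longest initial segment of $x_\delta$ in $M$. Then $x_\delta$ is trapped by the cuts $\{y:y\res(n+1)<s^\frown q\}$ with $q$ rational. So the sets $\{x_\delta\}$ form a layering of kind $1$.
\end{example}

\begin{example}\label{ex2}
Let $A\subseteq2^{<\omega_1}$ be a downward closed Aronszajn tree in which each node has two immediate successors and has extensions at all higher levels. For limit $\delta$ let $Y_\delta$ consist of $\aleph_1$ sequences of length $\delta$ which are not in $A$, but whose proper initial segments are. Order $L=\bigcup_\delta Y_\delta$ lexicographically. It contains no monotone $\omega_1$-sequence, since the restrictions of one to each level would stabilize and produce a cofinal branch of $A$.

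The nodes of $A$ whose sets of extensions are split by a given cut form a chain, which is countable. Hence all points of length at least $\gamma$ are free over $M$. Two of them are in the same class exactly when they have the same restriction to $\gamma$. The points of $Y_\delta$, for $\delta<\gamma$, are trapped by the cuts adjacent to the sets of extensions of nodes of height below $\delta$. So the sets $Y_\delta$ form a layering of kind $2$. There is no layering of kind $1$, because along a club any point which is free at one ordinal is free at all the earlier ones.
\end{example}

\section{Orders of size $\aleph_1$}\label{small}

This section is devoted to the following theorem.

\begin{thm}\label{dichotomy}
If $|L|\le\aleph_1$ and $L$ is not layered, then $L\in\D$.
\end{thm}

Countable orders are basic, so fix a non-layered $L$ of size $\aleph_1$. We will use Fact \ref{mrp} in the following standard form.

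\begin{lem}\label{measure}
Let $\chi$ be a large regular cardinal. For club many countable $N\prec H_\chi$, let $c_N$ be a relatively closed subset of $\delta_N=N\cap\omega_1$. Then there is a club $E\subseteq\omega_1$ such that each limit point $\delta$ of $E$ is $\delta_N$ for some such $N$ satisfying one of the following:
\begin{enumerate}
\item[(a)] $c_N\cap E$ is bounded in $\delta$;
\item[(b)] $D\cap\delta\subseteq c_N$ for some club $D\in N$, and $c_N$ includes a tail of $E\cap\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
If $D\cap\delta_N\subseteq c_N$ for some club $D\in N$, let $\Sigma(N)=[\omega_1]^\omega$. Otherwise let $\Sigma(N)=\{a\in[\omega_1]^\omega:\sup a\in\delta_N\setminus c_N\}$. This is an open stationary mapping, since $c_N$ is closed and every club in $[\omega_1]^\omega$ includes a club of ordinals. Take a reflecting sequence $\langle N_\nu:\nu<\omega_1\rangle$ and let $E=\{\delta_{N_\nu}:\nu<\omega_1\}$. Let $\nu$ be a limit. If the second case of the definition applies to $N_\nu$, we get (a). In the first case $D$ belongs to $N_\mu$ for all large $\mu<\nu$, so $\delta_{N_\mu}\in D$ for these $\mu$, and we get (b).
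\end{proof}

\begin{lem}\label{good}
There is a filtration for $L$ such that every $F_\alpha$ is countable, and every point which is free at a limit $\delta$ is free at all sufficiently large $\alpha<\delta$.
\end{lem}

\begin{proof}
Start with any filtration. For $I\in F_\delta$ let $c(I)$ be the set of $\alpha<\delta$ at which the points of $I$ are free. It is closed in $\delta$. If $\delta$ is a limit point of a club $E$, call $I$ \emph{$E$-persistent} if $c(I)$ includes a tail of $E\cap\delta$.

\emph{Step 1. For each club $E$, there are only nonstationarily many $\delta$ such that uncountably many members of $F_\delta$ are $E$-persistent.}

Otherwise, by pressing down, there are $\alpha_0$ and a stationary set $S$ of limit points of $E$ above $\alpha_0$ such that, for each $\delta\in S$, uncountably many $I\in F_\delta$ satisfy $E\cap[\alpha_0,\delta)\subseteq c(I)$. Let $Y_\delta$ consist of one point from each such $I$. Then $Y_\delta$ is $2$-large at $\delta$.

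Let $\gamma\ge\alpha_0$, and let $\gamma'$ be the least element of $E$ above $\gamma$. If $\delta>\gamma$ and $x\in Y_\delta$, then $x$ is free at $\gamma'$, so $[x]_\gamma$ meets the countable set $L_{\gamma'}$ by Lemma \ref{trap}(\ref{meets}). If $\delta<\gamma$ and $x\in Y_\delta$ is free at $\gamma$, then $[x]_\delta$ meets $L_\gamma$. For each $\delta<\gamma$ this happens for only countably many $x\in Y_\delta$. So $\bigcup_{\delta\ne\gamma}Y_\delta$ is not $2$-large at $\gamma$. We have found a layering of kind $2$, a contradiction.

\emph{Step 2. The set $S=\{\delta:F_\delta\text{ is uncountable}\}$ is nonstationary.}

Let $N\prec H_\chi$ be countable and contain the filtration. Suppose $\delta_N\in S$. For each club $D\in N$, the nonstationary set given by Step 1 belongs to $N$, and so does not contain $\delta_N$. We can therefore choose $I_N\in F_{\delta_N}$ which is not $D$-persistent for any club $D\in N$. Put $c_N=c(I_N)$. If $\delta_N\notin S$ put $c_N=\emptyset$. Apply Lemma \ref{measure}. At each limit point of $E$ which is in $S$, alternative (a) must hold. If $S$ were stationary, $L$ would be layered by Lemma \ref{criterion}.

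\emph{Step 3.} Whenever $F_\delta$ is countable and nonempty, list it as $\{I_{\delta,n}:n\in\omega\}$. For each $n$ apply Lemma \ref{measure} with $c_N=c(I_{\delta_N,n})$, or with $c_N=\emptyset$ if this is undefined. Let $E$ be the intersection of the resulting clubs. If $\delta\notin S$ is a limit point of $E$ and $I\in F_\delta$, then either $I$ is $E$-persistent or $c(I)\cap E$ is bounded in $\delta$. By Lemma \ref{criterion} the second possibility occurs for only nonstationarily many $\delta$. Take a club of limit points of $E$ avoiding these $\delta$ and $S$. The models indexed by this club form the required filtration.
\end{proof}

Fix such a filtration. Let $T$ be the tree of pairs $(\alpha,I)$, where $I$ is an $\alpha$-class, with $(\alpha,I)\le(\beta,J)$ if $\alpha\le\beta$ and $J\subseteq I$. We write $\Ht(t)$ for the level of $t$, and $t\res\alpha$ for its predecessor on level $\alpha$. For limit $\delta$ we have $[x]_\delta=\bigcap_{\alpha<\delta}[x]_\alpha$. Each level of $T$, in its natural linear order, is real and has size at most $\aleph_1$. Let
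\[
U=\{(\alpha,I)\in T:I\in F_\alpha\}.
\]

\begin{lem}\label{finite}
The set $U$ has no uncountable chain. Moreover, there is $U'\subseteq U$ such that:
\begin{enumerate}
\item each node of $T$ has only finitely many immediate successors in $U'$;
\item if $t\in U$ is on a limit level, then $t$ and all its sufficiently high predecessors are in $U'$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\{(\alpha,I_\alpha):\alpha\in A\}$ is an uncountable chain in $U$. Let $z$ be the cut consisting of the points which lie to the left of some $I_\alpha$. By Lemma \ref{invariant}(\ref{refine}), some $Z_\beta$ separates all pairs separated by $z$. Take $\alpha\in A$ above $\beta$. By Lemma \ref{trap}(\ref{meets}) there are $a<I_\alpha<b$ in $L_\alpha$ which are not separated by $Z_\beta$. But $a\in z$ and $b\notin z$, a contradiction.

Fix $n:U\to\omega$ which is injective on each level. We look for a function $g:U\to\omega$ and, for each $t\in U$ on a limit level, an ordinal $a(t)<\Ht(t)$, such that
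\begin{equation}\label{bound}
a(t)\le\alpha<\Ht(t)\ \Longrightarrow\ t\res\alpha\in U\ \text{ and }\ n(t\res(\alpha+1))\le g(t\res\alpha).
\end{equation}
Consider pairs $(g,a)$ of finite partial functions which satisfy (\ref{bound}) for all $t\in\dom(a)$, the inequality being required only when $t\res\alpha\in\dom(g)$. Order them by extension. Any $s\in U$ can be added to $\dom(g)$ by giving it a large enough value. By Lemma \ref{good}, any $t\in U$ on a limit level can be added to $\dom(a)$: choose $a(t)$ so high that the predecessors of $t$ from level $a(t)$ on are in $U\setminus\dom(g)$.

This poset is ccc. Given uncountably many conditions, we may assume that the sets $\dom(g)\cup\dom(a)$ form a $\Delta$-system, and that the conditions have the same restrictions to the root. Since $U$ has countable levels, we may assume that all other nodes in these sets are on higher levels than the nodes of the root. The lemma of Baumgartner, Malitz and Reinhardt \cite{BMR} says that, in a tree without uncountable chains, every uncountable family of disjoint finite sets has two members such that each node of one is incomparable with each node of the other. Apply it to the parts outside the root. If $s<t$ come from different ones of the two resulting conditions, then $s$ is in the root. Hence their union is a condition.

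By $\MA_{\aleph_1}$ the functions $g$ and $a$ exist. Let $U'$ consist of the nodes of $U$ on limit levels, together with all $u\in U$ which are immediate successors of some $s\in U$ with $n(u)\le g(s)$.
\end{proof}

For $t=(\alpha,I)\in T$ we define three subtrees with root $t$:
\begin{align*}
T^0_t&=\{(\beta,J)\ge t:J\text{ is a final segment of }I\},\\
T^1_t&=\{(\beta,J)\ge t:J\text{ is an initial segment of }I\},\\
T^2_t&=\{s\ge t:u\in U'\text{ whenever }t<u\le s\}.
\end{align*}
Each of them is closed under limits: a node above $t$ on a limit level belongs to $T^m_t$ if all its predecessors from $t$ on do. For $m=2$ this holds because the set of ordinals at which a point is free is closed.

The \emph{exit} of $x\in I$ from $T^m_t$ is the first node $(\beta,[x]_\beta)$ above $t$ which is not in $T^m_t$. It lies on a successor level. For large $\beta$ we have $x\in M_\beta$, so $[x]_\beta=\{x\}$ and $x$ is not free at $\beta$. Hence the exit exists unless $m=0$ and $x=\max I$, or $m=1$ and $x=\min I$. The classes of the exits, together with this possible exceptional point, form a convex partition $P^m_t$ of $I$.

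\begin{lem}\label{exits}
For all $t=(\alpha,I)\in T$ and $m<3$, the order $I/P^m_t$ is in $\D$.
\end{lem}

\begin{proof}
Let $m=0$. For $\beta\ge\alpha$ let $J_\beta$ be the $\beta$-class which is a final segment of $I$, or $\emptyset$ if there is none. The points which exit on level $\beta+1$ are those of $J_\beta\setminus J_{\beta+1}$. These sets move to the right as $\beta$ increases, and each is partitioned into $(\beta+1)$-classes. So $I/P^0_t$ is a well ordered sum of real orders of size at most $\aleph_1$. The case $m=1$ is symmetric.

Let $m=2$. For $s=(\beta,J)\in T^2_t$, remove from $J$ the classes of the finitely many immediate successors of $s$ in $T^2_t$. What remains has finitely many maximal convex subsets, which we call the \emph{blocks} of $s$. The blocks of all nodes of $T^2_t$ partition $I$. A block of $s$ is a union of $(\beta+1)$-classes, and these are pieces of $P^2_t$. So $I/P^2_t$ is a sum of real orders of size at most $\aleph_1$, indexed by the ordered set $B$ of all blocks.

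Attach the blocks of each $s$ to $T^2_t$ as terminal immediate successors of $s$. The resulting tree has countable levels and no uncountable chain. Incomparable nodes correspond to disjoint convex sets, so $B$ is a lexicographically ordered antichain of this tree. Therefore $B$ is countable or an Aronszajn line \cite[Section 5]{trees}. By Corollary \ref{aline}, $B\in\D$.
\end{proof}

\begin{lem}\label{limit}
For each $x\in L$ and each limit $\delta<\omega_1$ there is $m<3$ such that $(\delta,[x]_\delta)\in T^m_{(\alpha,[x]_\alpha)}$ for all sufficiently large $\alpha<\delta$.
\end{lem}

\begin{proof}
If $x$ is free at $\delta$, then $m=2$ works by Lemma \ref{finite}. Otherwise there is $\alpha<\delta$ such that $Z_\alpha$ traps $x$ over $M_\delta$. Then $I=[x]_\alpha$ does not meet $M_\delta$ on both sides of $x$. Suppose it has no point of $M_\delta$ to the right of $x$. If some cut $z\in M_\delta$ separated $x$ from a larger point of $I$, then $I$ would belong to $M_\delta$, being the unique $\alpha$-class split by $z$. Then $I\setminus z$ would meet $M_\delta$, which is impossible. So $[x]_\delta$ is a final segment of $I$, and $m=0$ works. In the other case $m=1$ works.
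\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
For $x\in L$ let $t_0(x)=(0,[x]_0)$. Let $t_{n+1}(x)$ be the exit of $x$ from $T^m_{t_n(x)}$, where $m\equiv n\pmod 3$. If there is no exit, the sequence stops.

The sequence stops for every $x$. Otherwise the levels of the $t_n(x)$ increase to a limit $\delta<\omega_1$. By Lemma \ref{limit} there are $m$ and $n\equiv m\pmod3$ with $(\delta,[x]_\delta)\in T^m_{t_n(x)}$. Then $t_{n+1}(x)$ is above level $\delta$, a contradiction.

Let $P_n(x)$ be the class of $t_n(x)$ if this node is defined, and $\{x\}$ otherwise. All points in the class of $t_n(x)$ have the same nodes $t_0,\dots,t_n$. So the $P_n$ form a refining sequence of convex partitions, and $P_n(x)=\{x\}$ for large $n$. The order $L/P_0$ is basic, and $I/P_{n+1}\in\D$ for each $I\in P_n$ by Lemma \ref{exits}. By Lemma \ref{closure}(3), $L\in\D$.
\end{proof}

\section{Larger orders}\label{large}

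Now let $L$ have any size. Fix a regular $\theta\ge\omega_2$ with $\Pow(\Pow(L))\in H_\theta$. The next theorem is the counterpart for $\D$ of the characterization of $\sigma$-scattered orders in \cite{IM}.

\begin{thm}\label{char}
$L\in\D$ if and only if the following three conditions hold.
\begin{enumerate}
\item[(a)] $L$ has no real suborder of size $\aleph_2$.
\item[(b)] $L$ has no layered suborder.
\item[(c)] Club many countable $M\prec H_\theta$ weakly trap every point of $L$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose $L\in\D$. By Theorem \ref{Dbqo}, $L$ is not wild, so (a) and (b) follow from Lemma \ref{dm} and Proposition \ref{wild}. For (c), let $M$ contain $L$ and a witnessing resolution, and let $x\in L\setminus M$. Let $I$ be the smallest member of the resolution which contains $x$ and belongs to $M$. The child $J$ of $I$ containing $x$ is not in $M$, and so is disjoint from $M$. If $I$ has at most $\aleph_1$ children, the cuts adjacent to them trap $x$ over $M$. Otherwise we may assume by symmetry that the children are well ordered. Let $z$ be the cut just below the first child in $M$ to the right of $J$, or the cut just above $I$ if there is no such child. Then $z\in M$ and $\{z\}$ traps $x$ over $M$.

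Conversely assume (a), (b) and (c). Build a partition tree $T$ of $L$: start with $L$, divide each set with more than one point into two nonempty convex parts, and take the nonempty intersections of chains at limit stages. The members of $T$ containing a point $x$ are well ordered by reverse inclusion, and the last one is $\{x\}$. A \emph{path} is a chain of non-singleton members of $T$ which is closed under supersets in $T$. For a set $\Pi$ of paths, let $P_\Pi(x)$ be the largest member of $T$ which contains $x$ and lies on no path in $\Pi$. This defines a convex partition $P_\Pi$, which becomes finer as $\Pi$ grows.

For a convex set $J$, the non-singleton members of $T$ which include a nonempty initial segment of $J$ form a path $q^-_J$. Define $q^+_J$ in the same way using final segments.

\medskip
\emph{Claim 1. If $|\Pi|\le\aleph_1$ then $L/P_\Pi\in\D$.}

First let $\Pi=\{q\}$. A piece lying to the left of some member of $q$ is the sibling of the first member of $q$ which does not include it. So such pieces are well ordered. Likewise the pieces lying to the right of some member of $q$ are reverse well ordered. There are at most two other pieces, and they lie between these two groups. Hence $L/P_{\{q\}}\in\D$. For two paths, $L/P_{\{q,q'\}}$ is a sum over $L/P_{\{q\}}$ of suborders of $L/P_{\{q'\}}$, so it is also in $\D$.

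In general, let $z_q$ be the cut consisting of the points to the left of some member of $q$, and let $Z=\{z_q:q\in\Pi\}$. No piece of $P_\Pi$ is split by $Z$, because a piece is included in or disjoint from each member of each $q\in\Pi$. Write $Z$ as the union of an increasing $\omega_1$-sequence of countable sets. The quotient of $L$ by each of these sets is real and embeds into $L$, so it has size at most $\aleph_1$ by (a). These quotients are the levels of a tree in which distinct members of $L/Z$ determine distinct cofinal branches. By Fact \ref{pfa}(\ref{branches}), $|L/Z|\le\aleph_1$. By (b) and Theorem \ref{dichotomy}, $L/Z\in\D$.

It remains to see that $J/P_\Pi\in\D$ for each $J\in L/Z$. Suppose $I\in q\in\Pi$ and $I$ meets $J$. If $J\cap z_q=\emptyset$, then no point of $J$ is to the left of $I$, so $I\in q^-_J$. Otherwise $J\subseteq z_q$. Let $y\in I\cap J$ and $y<y'\in J$. Some $I'\in q$ lies to the right of $y'$. As $y\notin I'$ we have $I'\subseteq I$, and so $y'\in I$. Thus $I\in q^+_J$. Therefore on $J$ the partition $P_\Pi$ agrees with the one given by the two paths $q^-_J\cap\bigcup\Pi$ and $q^+_J\cap\bigcup\Pi$. This proves Claim 1.

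\medskip
\emph{Claim 2. Suppose $M$ is a model for $L$ which contains $T$ and weakly traps $x$. Then there is $\Pi\in M$ with $|\Pi|\le\aleph_1$ such that $P_\Pi(x)$ lies on no path belonging to $M$.}

Note first that if $\Pi\in M$ and $P_\Pi(x)$ lies on a path $q\in M$, then $P_\Pi(x)\in M$, because it is the largest member of $q\setminus\bigcup\Pi$.

Let $Z\in M$ witness weak trapping. The members of $T$ split by a given cut form a path. Let $\Pi_0\in M$ be the set of these paths for the cuts in $Z$, and let $I=P_{\Pi_0}(x)$. If $\Pi_0$ is not as required, then $I\in M$ and $I$ is not a singleton. Since $Z$ does not split $I$, we may assume by symmetry that $I\cap M$ has no point to the right of $x$. Put $\Pi=\Pi_0\cup\{q^+_I\}$ and $J=P_\Pi(x)\subseteq I$. If $\Pi$ is not as required either, then $J\in M$ and $J$ is not a singleton. As $J\notin q^+_I$, some point of $I$ is to the right of $J$. By elementarity there is such a point in $M$. This contradiction proves Claim 2.

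\medskip
Fix a large regular $\chi$. Call $N\prec H_\chi$ \emph{admissible} if $\omega_1\cup\{L,T,\theta\}\subseteq N$. Let $P_N$ be the partition given by the set of all paths in $N$.

\medskip
\emph{Claim 3. If $N$ is admissible and $x\in L$, there is $\Pi\in N$ with $|\Pi|\le\aleph_1$ and $P_\Pi(x)=P_N(x)$.}

Each $\Pi\in N$ of size at most $\aleph_1$ is a subset of $N$. So if the claim fails, for each such set of paths we can choose a path $q(\Pi)\in N$ on which $P_\Pi(x)$ lies. Take a countable $M\prec N$ which contains $L,T,\theta$ and is closed under $\Pi\mapsto q(\Pi)$. It contains a club witnessing (c), so $M\cap H_\theta$ is in that club. Thus $M$ weakly traps $x$, contrary to Claim 2.

\medskip
We now show by induction on $|N|$ that $L/P_N\in\D$ for all admissible $N$. For $|N|=\aleph_1$ this is Claim 1. Otherwise take a continuous increasing chain $\langle N_i:i\le\lambda\rangle$ of admissible models, with $\lambda$ a limit, $N_\lambda=N$, and $|N_i|<|N|$ for $i<\lambda$. Let $x\in L$ and let $i\le\lambda$ be a limit. The set $\Pi$ given by Claim 3 for $N_i$ belongs to some $N_j$ with $j<i$, and so $P_{N_j}(x)=P_{N_i}(x)$. It follows that the decreasing sequence $\langle P_{N_i}(x):i<\lambda\rangle$ takes only finitely many values, the last of which is $P_N(x)$. By the induction hypothesis and Lemma \ref{closure}, $L/P_N\in\D$.

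For $N=H_\chi$ the pieces of $P_N$ are singletons. Hence $L\in\D$.
\end{proof}

We use $\MM$ or $\PFA^+$ only to remove condition (c). The next lemma combines Moore's forcing with standard arguments for stationary reflection.

\begin{lem}\label{mrpplus}
Assume $\MM$ or $\PFA^+$. Let $\Sigma$ be an open stationary mapping and let $\mathcal S\subseteq\dom(\Sigma)$ be stationary. Then $\Sigma$ has a reflecting sequence for which $\{\nu:M_\nu\in\mathcal S\}$ is stationary.
\end{lem}

\begin{proof}
Let $\mathbb P$ be the forcing of Fact \ref{mrp}. The generic sequence is a club in $[H_\chi^V]^\omega$. By properness, $\{\nu:M_\nu\in\mathcal S'\}$ is forced to be stationary for every stationary $\mathcal S'\subseteq\dom(\Sigma)$ in $V$. This gives the lemma under $\PFA^+$.

Assume $\MM$. Then the nonstationary ideal on $\omega_1$ is $\aleph_2$-saturated \cite{FMS}. As in \cite{FJ}, there is a stationary $A\subseteq\omega_1$ such that $\mathcal S_B=\{M\in\mathcal S:M\cap\omega_1\in B\}$ is stationary for all stationary $B\subseteq A$. Indeed, take a maximal antichain among the stationary $B$ for which $\mathcal S_B$ is nonstationary, and let $A$ be the complement of its diagonal union.

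In $V^{\mathbb P}$ the set $A'=\{\nu:\nu\notin A\text{ or }M_\nu\in\mathcal S\}$ has stationary intersection with every stationary subset of $\omega_1$ from $V$. Shooting a club through $A'$ with countable closed conditions preserves $\omega_1$ and the stationary subsets of $A'$. So $\MM$ applies to the two step iteration. It gives a reflecting sequence and a club $D$ such that $M_\nu\in\mathcal S$ for all $\nu\in D\cap A$.
\end{proof}

\begin{prop}\label{reflect}
Assume $\MM$ or $\PFA^+$. If condition (c) of Theorem \ref{char} fails, then $L$ has a layered suborder.
\end{prop}

\begin{proof}
For stationarily many countable $N\prec H_\theta$ we can choose $x_N\in L$ which is not weakly trapped by $N$. Take a regular $\lambda>|H_\theta|$ and a much larger regular $\chi$. We define $\Sigma$ on the countable $M\prec H_\chi$ which contain $L,\theta,\lambda$ and the map $N\mapsto x_N$. Let $\mathcal S$ be the stationary set of those $M$ for which $x=x_{M\cap H_\theta}$ is defined. For such $M$ put
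\[
\Sigma(M)=\{N\in[H_\theta]^\omega:N\text{ traps }x\}.
\]
For other $M$ put $\Sigma(M)=[H_\theta]^\omega$.

We check that $\Sigma$ is open stationary. Let $M\in\mathcal S$ and $x$ be as above. If $Z$ witnesses that $N$ traps $x$, it does so for every $N'\subseteq N$ with $Z\in N'$. Now let $E\in M$ be a club in $[H_\theta]^\omega$. By Fact \ref{pfa}(\ref{guess}) there is a guessing model $G\prec H_\lambda$ in $M$, of size $\aleph_1$, with $E,L\in G$. The set of cuts in $G$ belongs to $M\cap H_\theta$ and has size at most $\aleph_1$. So there are $a<x<b$, with $a,b\in M$, which are separated by no cut in $G$. In particular $a$ and $x$ have the same position over $G$.

We claim that $G$ traps $a$. Let $d=(-\infty,a)$. Suppose $d\cap D\notin G$ for some countable $D\subseteq L$ in $G$. Then the cuts $(-\infty,p]$ for $p\in D$ trap $a$ over $G$: if they did not separate $c<a<c'$ with $c,c'\in G$, then $d\cap D=(-\infty,c)\cap D$ would be in $G$. If there is no such $D$, there is $e\in G$ with $e\cap G=d\cap G$. By elementarity $e$ is a cut of $L$, and $\{e\}$ traps $a$ over $G$. This proves the claim.

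Some $N\in E\cap G$ contains the witness just found. Since $N\subseteq G$, it traps $a$. As $a\in M$, by elementarity there is $N\in E\cap G\cap M$ which traps $a$. This $N$ also traps $x$, so $N\in\Sigma(M)\cap E\cap M$.

Take a reflecting sequence as in Lemma \ref{mrpplus}. Put $N_\nu=M_\nu\cap H_\theta$, $K_\nu=L\cap N_\nu$, $K=\bigcup_\nu K_\nu$, and $x_\nu=x_{N_\nu}$ when this is defined. Then $x_\nu\in K_{\nu+1}\setminus K_\nu$, so $|K|=\aleph_1$. By pressing down there are $\nu_0$ and a stationary set $S$ of limit ordinals above $\nu_0$ such that, for $\nu\in S$,
\begin{equation}\label{once}
N_\nu\text{ does not trap }x_\nu,\quad\text{but}\quad N_\mu\text{ traps }x_\nu\text{ whenever }\nu_0<\mu<\nu.
\end{equation}

Choose a filtration for $K$ whose first model contains $\langle N_\nu:\nu<\omega_1\rangle$. For club many $\gamma$, its $\gamma$th model includes $N_\gamma$ and meets $K$ in $K_\gamma$. For such $\gamma$, if $\nu\in S$ and $\nu_0<\gamma<\nu$, then $x_\nu$ is not free at $\gamma$ in $K$. By Lemma \ref{criterion} it now suffices to show that $x_\nu$ is free at $\nu$ in $K$ for stationarily many $\nu\in S$.

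Suppose not. By pressing down, there are a countable set $Z$ of cuts of $K$ and a stationary $S'\subseteq S$ such that $Z$ traps $x_\nu$ over $K_\nu$ for all $\nu\in S'$. Choose $\mu$ such that $K_\mu$ meets $z'\setminus z$ whenever $z\subsetneq z'$ are in $Z$. Let $\nu\in S'$ be above $\mu$. The cuts of $L$ adjacent to points of $K_\mu$ form a countable set in $N_\nu$. So by (\ref{once}) there are $a<x_\nu<b$ with $a,b\in K_\nu$ and $[a,b]\cap K_\mu=\emptyset$. Exactly one $z_\nu\in Z$ separates $a$ and $b$. This cut must also separate every closer pair from $K_\nu$ around $x_\nu$. Therefore
\[
z_\nu\cap K_\nu=\{c\in K_\nu:c<x_\nu\}.
\]
Take $\nu<\nu'$ in $S'$ above $\mu$ with $z_\nu=z_{\nu'}$. Then $x_\nu$ and $x_{\nu'}$ have the same position over $N_\nu$. By (\ref{once}), $N_\nu$ traps one of them and not the other, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{last}

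It remains to identify $\D$ with $\W$.

\begin{lem}\label{equal}
$\PFA$ implies that $\D=\W$.
\end{lem}

\begin{proof}
By Lemma \ref{closure} and Corollary \ref{aline}, we only need to show that $\D$ is closed under countable unions. Let $L=\bigcup_nK_n$ with each $K_n\in\D$. We verify the conditions of Theorem \ref{char} for $L$, knowing that they hold for each $K_n$. Condition (a) is clear, (b) follows from Proposition \ref{wild}, and (c) follows from Lemma \ref{trap}(\ref{sub}).
\end{proof}

Theorem \ref{mainbqo} follows from this lemma and Theorem \ref{Dbqo}.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{mainbqo}, (1) implies both (2) and (3). Each of these implies (4). By Lemma \ref{dm}, Proposition \ref{wild} and $2^{\aleph_0}=\aleph_2$, (4) implies (5). So far only $\PFA$ has been used. If (5) holds, then $L\in\W$ by Proposition \ref{reflect} and Theorem \ref{char}. When $|L|\le\aleph_1$ we can use Theorem \ref{dichotomy} instead, and $\PFA$ suffices.

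Finally, every member of a hereditary wqo class satisfies (2), and so belongs to $\W$.
\end{proof}

The theorem of Ishiu and Moore is a special case, and we obtain it from $\MM$ as well as from $\PFA^+$.

\begin{cor}
Assume $\MM$ or $\PFA^+$. Then every minimal non-$\sigma$-scattered order is a real type or a Countryman line.
\end{cor}

\begin{proof}
If $L$ is minimal, its suborders are wqo by Theorem \ref{laver}, so $L\in\W$. The $\sigma$-scattered orders are closed under sums and countable unions. By induction on the generation of $\W$, every non-$\sigma$-scattered suborder of a member of $\W$ therefore contains a real type or an Aronszajn line. An Aronszajn line contains a Countryman line by \cite{basis}. By minimality, $L$ embeds into the real type or Countryman line which it contains.
\end{proof}

We end with some remarks on the hypotheses. Theorem \ref{main} cannot be proved in $\ZFC$. The minimal order constructed in \cite{LR} has well quasi ordered suborders, but it contains no real or Aronszajn type and so lies outside $\W$. In the model of \cite{LRM} there is a largest hereditary wqo class, but it is just Laver's class. Under $\diamondsuit$ there is no largest class at all. Indeed, Shalev \cite{Shalev} constructs from $\diamondsuit$ an infinite antichain of minimal non-$\sigma$-scattered orders, and each of them generates a hereditary wqo class.

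On the other hand, $\PFA$ was enough everywhere except in Lemma \ref{mrpplus} and its application in Proposition \ref{reflect}. This leaves the following question.

\begin{question}
Does $\PFA$ alone imply that every linear order whose suborders are well quasi ordered belongs to $\W$?
\end{question}

\end{document}
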